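\documentclass{article}
\usepackage[a4paper, margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\GL}{\mathrm{GL}}

\title{Franks' lemma for horseshoes, and blenders as its obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Franks' lemma realises any small change of the derivative along a periodic orbit by a $C^1$-small perturbation. We extend it from periodic orbits to entire horseshoes, in every dimension, and show that it breaks down at the threshold where blenders appear. If every ergodic measure on a horseshoe has entropy smaller than the moduli of all its Lyapunov exponents, then every nearby continuous cocycle is exactly the derivative of a nearby diffeomorphism over the continuation. If a measure of a $C^2$ map satisfies the opposite strict inequality for some exponent, then a small perturbation creates a blender, and the blender makes this realisation robustly impossible. The same threshold separates purely unrectifiable horseshoes from those that meet a curve in positive length. For the three-dimensional H\'enon-like family it lies at centre expansion $2$.
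\end{abstract}

\section{Introduction}

Blenders, due to Bonatti and D\'iaz \cite{BD}, are hyperbolic sets whose stable set cannot be moved off certain discs, although the dimensions are too small for transversality. They underlie many constructions of robustly nonhyperbolic dynamics. Their definition involves an auxiliary family of discs. Hammerlindl, McAlister and Tucker \cite{HMT} build such families by computer, and ask at which parameter of a H\'enon-like family they cease to exist. Behind this lies a more general question: what distinguishes a horseshoe that blends from one that does not?

We answer it in terms of a basic tool of $C^1$ dynamics. Franks' lemma \cite{Fr} says that the derivative along a periodic orbit can be changed freely, so that perturbation problems become problems about matrices. Its proof, like those of its refinements \cite{Go, BCF}, works in small disjoint balls around finitely many points. On a horseshoe there are no such balls. Moreover, the perturbation moves the very set on which the derivative is to be controlled. We show that the lemma holds nevertheless, up to the threshold at which blenders appear.

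Let $\Lambda$ be a horseshoe of a diffeomorphism $f$ of a closed $d$-manifold $M$. For $g$ near $f$, let $h_g:\Lambda\to\Lambda_g$ be the conjugacy to its continuation. We fix a chart around $\Lambda$, so that derivatives are matrices. We call $\Lambda$ \textit{flexible} if for every $C^1$-neighbourhood $\mathcal U$ of $f$ there is $\delta>0$ with the following property: for each continuous $A:\Lambda\to\GL(d,\R)$ with $\sup_\Lambda|A-Df|\le\delta$, some $g\in\mathcal U$ satisfies
\[ Dg(h_g(x))=A(x)\quad\text{for all }x\in\Lambda. \]
A set is \textit{purely unrectifiable} if it meets every Lipschitz curve in zero length. For an ergodic measure $\mu$, let $h(\mu)$ be its entropy and $\chi(\mu)$ the smallest modulus of its Lyapunov exponents. We call $\Lambda$ \textit{thin} if $h(\mu)<\chi(\mu)$ for every ergodic $\mu$ on $\Lambda$.

\begin{theo}\label{theo:main}
Let $\Lambda$ be a horseshoe of a $C^1$ diffeomorphism $f$.
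\begin{enumerate}[(a)]
\item If $\Lambda$ is thin, then for every $g$ in a $C^1$-neighbourhood of $f$ the horseshoe $\Lambda_g$ is flexible, is purely unrectifiable, and has no hyperbolic blender for $g$ or $g^{-1}$.
\item If $f$ is $C^2$ and $h(\mu)>\chi(\mu)$ for some ergodic $\mu$ on $\Lambda$, then $f$ lies in the closure of a $C^1$-open set of diffeomorphisms for which all three properties fail.
\end{enumerate}
\end{theo}

So, for a $C^2$ horseshoe with $\max_\mu(h(\mu)-\chi(\mu))\neq0$, three conditions are equivalent: robust absence of blenders, robust validity of Franks' lemma, and robust pure unrectifiability. No domination inside $E^s$ or $E^u$, conformality or bunching is assumed. Every horseshoe of a $C^2$ surface diffeomorphism is thin, by \cite[Theorem 4.11]{Bo} applied to $f$ and $f^{-1}$.

The flexibility in (a) is the case $E^c=\{0\}$ of the next theorem, which also applies to the strong directions of a blender. We call an invariant subbundle \textit{thin} if, for every ergodic $\mu$, all exponents of $\mu$ in that subbundle have modulus greater than $h(\mu)$.

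\begin{theo}[Franks' lemma for horseshoes]\label{theo:franks}
Let $T_\Lambda M=E^{ss}\oplus E^c\oplus E^{uu}$ be a dominated splitting in which $E^{ss}\subset E^s$ and $E^{uu}\subset E^u$ are thin. Let $F$ be a continuous extension of $E^{ss}\oplus E^{uu}$ to a neighbourhood of $\Lambda$. Then there are $\delta,C>0$ such that the following holds. Given a continuous $A$ with $\sup_\Lambda|A-Df|\le\delta$, a neighbourhood $V$ of $\Lambda$ and $\eta>0$, there is a $C^1$ map $v$ supported in $V$, with
\[ \sup|v|\le\eta\quad\text{and}\quad\sup|Dv|\le C\sup_\Lambda|A-Df|, \]
for which $g=f\circ(\mathrm{id}+v)$ satisfies $Dg(h_g(x))w=A(x)w$ for all $x\in\Lambda$ and $w\in F(h_g(x))$.
\end{theo}

The centre direction of a blender cannot be included. To state this we use a form of the usual covering property, given in Definition \ref{def:cover}.

\begin{theo}\label{theo:rigid}
A covering blender is neither flexible nor purely unrectifiable.
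\end{theo}

Flexibility turns theorems on generic continuous cocycles into theorems on generic diffeomorphisms. For example, it yields a Ma\~n\'e--Bochi--Viana theorem for the measure of maximal entropy, with no invariant volume.

\begin{coro}\label{coro:generic}
If $\Lambda$ is thin, then $g\mapsto Dg\circ h_g$ is a continuous open map from a $C^1$-neighbourhood $\mathcal U$ of $f$ to $C^0(\Lambda,\GL(d,\R))$. For a dense set of $g\in\mathcal U$, the restriction of $Dg$ to $\Lambda_g$ is locally constant. For a residual set of $g\in\mathcal U$, the Oseledets splitting of the measure of maximal entropy of $\Lambda_g$ extends to a dominated splitting over $\Lambda_g$.
\end{coro}

We also apply the results to the family studied in \cite{HMT},
\begin{equation}\label{eq:H}
f_\xi(x,y,z)=(4x^2+0.3y-2.375,\;x,\;\xi z+x),
\end{equation}
for which blenders were verified when $\xi\in(1,1.712]$.

\begin{coro}\label{coro:henon}
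The horseshoe of $f_\xi$ falls under case (a) of Theorem \ref{theo:main} for $\xi>2$, and under case (b) for $1<\xi<2$. In the second range, Theorem \ref{theo:franks} applies with $E^c$ the $z$-direction.
\end{coro}

The closest earlier result is the linearisation theorem of Avila, Crovisier and Wilkinson \cite[Theorem B]{ACW}, which they too describe as a Franks' lemma for horseshoes. It applies to all horseshoes, but it replaces $\Lambda$ by a smaller one and produces a constant derivative there. Theorem \ref{theo:franks} keeps every orbit and prescribes an arbitrary cocycle. A different kind of $C^1$ softness of thin Cantor sets was found by Moreira \cite{Mo}, who showed that on the line they have no $C^1$-stable intersections. Asaoka \cite{As} used blenders to show that this fails in higher dimension. The creation of blenders above the threshold goes back to Moreira and Silva \cite{MS}; what is new in Theorem \ref{theo:main}(b) is the failure of the other two properties.

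The proof of Theorem \ref{theo:franks} starts from the fact that the derivative of a uniformly small function can be almost prescribed on a \emph{fixed} purely unrectifiable set. This idea comes from Alberti, Cs\"ornyei and Preiss \cite{ACP}; see also \cite{MP}. To handle the motion of the set, we enlarge the perturbations to Lipschitz ones, which form a compact convex set in the uniform topology. We show that all their horseshoes remain unrectifiable in the relevant directions. A fixed point argument then gives a smooth perturbation that has almost the right derivative on \emph{its own} horseshoe.

Section \ref{sec:back} contains the definitions, and Section \ref{sec:scheme} the fixed point argument. In Section \ref{sec:thin} we prove Theorems \ref{theo:franks} and \ref{theo:main}(a). Theorem \ref{theo:rigid} is proved in Section \ref{sec:rigid}, and Theorem \ref{theo:main}(b) in Section \ref{sec:constr}. Section \ref{sec:appl} derives the corollaries, and Section \ref{sec:disc} describes what is left open.

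\section{Background and definitions}\label{sec:back}

A \textit{horseshoe} is an infinite, transitive, totally disconnected, locally maximal hyperbolic set. It can be covered by finitely many disjoint coordinate patches, so we identify a neighbourhood $U$ of $\Lambda$ with an open subset of $\R^d$. We fix a compact neighbourhood $\D=\D_1\cup\dots\cup\D_k$ of $\Lambda$, with the $\D_i$ compact and disjoint, such that
\[ \Lambda=\bigcap_{n\in\mathbb Z}f^n(\D),\qquad \D\cup f(\D)\cup f^{-1}(\D)\subset U. \]
We choose the $\D_i$ so that itineraries identify $f|_\Lambda$ with a transitive one-step subshift of finite type. For $g$ close to $f$ in the $C^1$ topology, $\Lambda_g=\bigcap_n g^n(\D)$ and $h_g$ preserves itineraries. We write $W^s_{\rm loc}(\Lambda_g)$ for the set of points whose forward $g$-orbit stays in $\D$.

\begin{deff}[Hyperbolic blender, as in \cite{HMT}]
A \textit{hyperbolic blender} for $f$ and $\Lambda$ is a non-empty family of $C^1$ discs of some dimension $u$, with $1\le u<\dim E^u$, all of which meet $W^s_{\rm loc}(\Lambda_g)$ for all $g$ in some $C^1$-neighbourhood of $f$.
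\end{deff}

Suppose that $E^u=E^c\oplus E^{uu}$ is dominated. Then the unstable manifolds of $\Lambda$ are foliated by strong unstable leaves, whose compact pieces depend continuously on the point and on the diffeomorphism \cite{HPS}. We write $W^u_r$ and $W^{uu}_r$ for discs of radius $r$ in these manifolds. The next definition says that each leaf near a certain set $G$ is mapped onto a leaf through $G$. It is a version of the recurrent compact criterion of \cite{MY, MS}, and the analogue for leaves of the u-tube condition of \cite{HMT}.

\begin{deff}[Covering blender]\label{def:cover}
A horseshoe $\Lambda$ is a \textit{covering blender} if there is a dominated splitting $E^u=E^c\oplus E^{uu}$ with $\dim E^c=1$ and $E^{uu}\ne\{0\}$, and the following holds. For every small $R>0$ there are $\rho>0$, $q\ge1$ and a $C^1$-neighbourhood $\mathcal U$ of $f$ such that each $g\in\mathcal U$ admits a non-empty set $G\subset\Lambda_g$ satisfying
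\begin{itemize}
\item[(C)] if $p\in\Lambda_g$ is within $\rho$ of $G$ and $y\in W^u_\rho(p)$, then $g^q(y')\in G$ for some $y'\in W^{uu}_R(y)$.
\end{itemize}
\end{deff}

We also need perturbations that are only Lipschitz. For $v:\R^d\to\R^d$ vanishing outside $\D$, put $\|v\|=\max(\sup|v|,\operatorname{Lip}v)$. If $\|v\|\le\frac12$, then $\mathrm{id}+v$ is a homeomorphism preserving $\D$, with inverse $\mathrm{id}+v'$ where $\|v'\|\le2\|v\|$. We extend it to $M$ by the identity and set
\[ f_v=f\circ(\mathrm{id}+v),\qquad\Lambda_v=\bigcap_{n\in\mathbb Z}f_v^n(\D). \]

\begin{lemma}\label{lem:usc}
Suppose that $\|v_j\|\le\frac12$ and $v_j\to v$ uniformly. If $x_j\in\Lambda_{v_j}$ and $x_j\to x$, then $x\in\Lambda_v$, and the itineraries of the $x_j$ converge to that of $x$.
\end{lemma}

\begin{proof}
For each $n\in\mathbb Z$ we have $f_{v_j}^n\to f_v^n$ uniformly, and the $\D_i$ are compact and disjoint.
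\end{proof}

In particular, for an open set $O$, the condition $\Lambda_v\subset O$ is open in the uniform topology. Also, among $C^1$ maps $v$ with $\|v\|$ small, the conjugacy $h_v:=h_{f_v}$ is continuous in $v$ for the uniform topology.

\section{A general perturbation scheme}\label{sec:scheme}

Hyperbolicity is not used in this section. Let $F$ be a continuous field of subspaces on $\D$, let $P(x)$ be the orthogonal projection onto $F(x)$, and let $0<\theta\le1$.

\begin{deff}
A compact set $K\subset\D$ is \textit{$(F,\theta)$-null} if, for every Lipschitz curve $c:[0,1]\to\R^d$,
\[ |c'(t)-P(c(t))c'(t)|\ge\theta|c'(t)|\quad\text{for almost every $t$ with }c(t)\in K. \]
\end{deff}

For $F=\R^d$ this says that $c'=0$ almost everywhere on $c^{-1}(K)$. By the area formula, that is pure unrectifiability. The next lemma adapts the width functions of \cite{ACP}.

\begin{lemma}\label{lem:lip}
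Let $K$ be $(F,\theta)$-null and let $V$ be open, with $K\subset V\subset\D$. Let $b$ be a continuous covector field on $V$ with $|b|\le\beta$, where $\beta>0$. For every $\eta>0$ there is $\varphi\in C_c^\infty(V)$ with
\[ \sup|\varphi|\le\eta,\qquad\sup|D\varphi|\le(2+\theta^{-1})\beta,\qquad|(D\varphi-b)P|<\eta\ \text{ on }K. \]
\end{lemma}

\begin{proof}
Put $\beta'=(1+\theta^{-1})\beta$ and
\[ L(x,w)=b(x)w+\theta^{-1}\beta\,|w-P(x)w|. \]
Then $|L|\le\beta'|w|$, and $L\ge0$ whenever $|w-Pw|\ge\theta|w|$. For large $n$, the function $\sigma_n(x)=\max(0,1-n\operatorname{dist}(x,K))$ is supported in $V$. Define on $\R^d\times\R^d$
\[ L_n(x,w)=\sigma_n(x)L(x,w)+(1-\sigma_n(x))\beta'|w|. \]
These functions are continuous, and convex and positively homogeneous in $w$. They increase to a function $L_\infty$ equal to $L$ over $K$ and to $\beta'|w|$ elsewhere. By hypothesis, $L_\infty(c,c')\ge0$ almost everywhere along every Lipschitz curve.

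Let $m_n\le0$ be the infimum of $\int_0^1L_n(c,c')\,dt$ over all $1$-Lipschitz curves. We claim that $m_n\to0$. Otherwise there are $a>0$ and $1$-Lipschitz curves $c_n$ with $\int L_n(c_n,c_n')\le-a$. These meet $V$, so along a subsequence $c_n\to c$ uniformly and $c_n'\to c'$ weakly in $L^2$. For fixed $j$, continuity and convexity give
\[ \int L_j(c,c')\le\liminf_n\int L_j(c_n,c_n')\le-a. \]
By monotone convergence $\int L_\infty(c,c')\le-a$, a contradiction.

Given $\tau>0$, fix $n$ with $m_n\ge-\tau$, and set
\[ \psi(x)=\inf_c\int\big(L_n(c,c')+\tau|c'|\big)\,dt, \]
the infimum being over Lipschitz curves of any length that end at $x$. Constant curves give $\psi\le0$. Any curve can be cut into pieces of length one, each contributing at least $m_n+\tau\ge0$, and a shorter piece contributing at least $-\tau$. Hence $|\psi|\le\tau$. Appending a straight segment to a curve shows that $\psi$ is $(\beta'+\tau)$-Lipschitz, and that
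\[ D\psi(x)w\le L_n(x,w)+\tau|w| \]
wherever $\psi$ is differentiable.

A sufficiently fine mollification $\tilde\psi$ satisfies the same supremum and Lipschitz bounds, and $D\tilde\psi(x)w\le L(x,w)+2\tau|w|$ for $x\in K$. Applying this to $\pm w\in F(x)$ gives $|(D\tilde\psi-b)P|\le2\tau$ on $K$. Finally, multiply $\tilde\psi$ by a fixed cutoff in $C^\infty_c(V)$ that equals one near $K$, and take $\tau$ small.
\end{proof}

We now allow the set to depend on the perturbation. The partition of unity argument below is the one behind Browder's fixed point theorem \cite{Br}. Put $C_0=\sqrt d\,(2+\theta^{-1})$.

\begin{prop}\label{prop:fix}
Let $0<\epsilon\le\frac12$, and suppose that $\Lambda_v$ is $(F,\theta)$-null whenever $\|v\|\le\epsilon$. Let $\|\bar v\|\le\epsilon/2$, and let $V$ be open with $\Lambda_{\bar v}\subset V\subset\D$. Let $B$ be a continuous matrix field on $\D$ with $|B|\le\beta$, where $0<C_0\beta\le\epsilon/2$. Then for every $\eta>0$ there is $v\in C_c^\infty(V,\R^d)$ with
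\[ \sup|v|\le\eta,\qquad\sup|Dv|\le C_0\beta,\qquad|(Dv-B)P|<\eta\ \text{ on }\Lambda_{\bar v+v}. \]
\end{prop}

\begin{proof}
Let $\mathcal K$ be the set of maps $v$ vanishing outside $\D$ with $\sup|v|\le\eta$ and $\operatorname{Lip}v\le C_0\beta$. It is convex, and compact in the uniform topology. By Lemma \ref{lem:usc} we may decrease $\eta$ so that $\eta\le\epsilon/2$ and $\Lambda_{\bar v+v}\subset V$ for all $v\in\mathcal K$.

For each $v\in\mathcal K$, apply Lemma \ref{lem:lip} to $K=\Lambda_{\bar v+v}$ and to the rows of $B$. We obtain $v^*\in\mathcal K\cap C_c^\infty(V,\R^d)$ and an open set $O(v)\supset\Lambda_{\bar v+v}$ on which $|(Dv^*-B)P|<\eta$. The sets
\[ \mathcal N(v)=\{v'\in\mathcal K:\Lambda_{\bar v+v'}\subset O(v)\} \]
form an open cover of $\mathcal K$. Choose a finite subcover $\mathcal N(v_1),\dots,\mathcal N(v_n)$ and a subordinate partition of unity $p_1,\dots,p_n$. The continuous map $v\mapsto\sum_ip_i(v)v_i^*$ sends the convex hull of $v_1^*,\dots,v_n^*$ to itself. By Brouwer's theorem it has a fixed point $v$, which lies in $\mathcal K\cap C_c^\infty(V,\R^d)$. Whenever $p_i(v)>0$ we have $\Lambda_{\bar v+v}\subset O(v_i)$. Therefore, on $\Lambda_{\bar v+v}$,
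\[ |(Dv-B)P|\le\sum_ip_i(v)\,|(Dv_i^*-B)P|<\eta. \qedhere \]
\end{proof}

\section{Thin horseshoes}\label{sec:thin}

We work under the hypotheses of Theorem \ref{theo:franks}. After shrinking $\D$, we extend the three bundles continuously to $\D$, with $E^{ss}\oplus E^{uu}=F$, and write $w=w^{ss}+w^c+w^{uu}$. Assume for the moment that $E^{uu}\ne\{0\}$. For $x\in\Lambda$ put
\[ a_n(x)=\big|(Df^n(x)|_{E^{uu}})^{-1}\big|. \]
For an admissible word $\omega$ of length $n$, let $a_\omega$ be the maximum of $a_n$ over the points of $\Lambda$ whose itinerary on $[0,n-1]$ is $\omega$.

\begin{lemma}\label{lem:sum}
We have $\sum_{|\omega|=n}a_\omega\to0$ as $n\to\infty$. Moreover, thinness persists under $C^1$-small perturbations.
\end{lemma}

\begin{proof}
The sequence $\log a_n$ is subadditive. The subadditive variational principle \cite{CFH} gives
\[ \limsup_n\frac1n\log\sum_{|\omega|=n}a_\omega\le\sup_\mu\Big(h(\mu)+\inf_n\frac1n\int\log a_n\,d\mu\Big), \]
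where $\mu$ ranges over all invariant probability measures. On a subshift, the expression in brackets is affine and upper semicontinuous in $\mu$. So its supremum is attained at an ergodic measure, and is negative by thinness. If we replace $Df$ by $Dg\circ h_g$, the expression is jointly upper semicontinuous in $(g,\mu)$. Hence the supremum stays negative for $g$ near $f$. The same applies to $E^{ss}$ and $f^{-1}$.
\end{proof}

Let $\mathcal C(x)=\{w:|w^{uu}|\ge|w|/4\}$. The next estimate concerns pairs of points, so it does not require the perturbation to be differentiable.

\begin{lemma}\label{lem:pairs}
There are $\epsilon>0$ and $N,m\ge1$ with the following property. Let $g=f_v$ with $\|v\|\le\epsilon$, and let $X=\{x:g^j(x)\in\D\text{ for all }j\ge-m\}$. For $n\ge1$, let $\mathcal S_n$ be the partition of $X$ by itineraries on $[-m,nN+m]$. Then there are numbers $\rho_S>0$ with $\sum_{S\in\mathcal S_n}\rho_S\to0$ such that
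\[ x,y\in S\ \text{ and }\ y-x\in\mathcal C(x)\quad\Longrightarrow\quad|y-x|\le\rho_S. \]
The sets $S$ can be taken of arbitrarily small diameter.
\end{lemma}

\begin{proof}
Choose $N$ so large that $6\sum_{|\omega|=N}a_\omega\le\frac12$ and, by domination,
\[ |Df^N(p)(w-w^{uu})|\le\tfrac14|Df^N(p)w^{uu}|\quad\text{for }p\in\Lambda,\ w\in\mathcal C(p). \]
For such $w$, the image $w_1=Df^N(p)w$ satisfies $|w_1^{uu}|\ge\frac45|w_1|$ and $|w|\le\frac{16}3a_N(p)|w_1|$.

Suppose that $x$ is within $r$ of some $p\in\Lambda$ and that $|y-x|\le r$. As $r,\epsilon\to0$, we have uniformly
\[ g^N(y)-g^N(x)=Df^N(p)(y-x)+o(|y-x|). \]
So we may fix $r$ and $\epsilon$ small enough that $x$ has the same itinerary $\omega$ as $p$ on $[0,N-1]$, and that $y-x\in\mathcal C(x)$ implies
\begin{equation}\label{eq:step}
g^N(y)-g^N(x)\in\mathcal C(g^N(x)),\qquad|y-x|\le6a_\omega|g^N(y)-g^N(x)|.
\end{equation}
Next take $m$ large and decrease $\epsilon$. Then every point of $X$ is within $r$ of $\Lambda$, and points of $X$ with the same itinerary on $[-m,m]$ are within $r$ of each other. Indeed, limits of counterexamples with $m\to\infty$ and $\epsilon\to0$ would lie in $\Lambda$, where itineraries separate points.

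If the itinerary of $S\in\mathcal S_n$ on $[0,nN-1]$ consists of the words $\omega_1,\dots,\omega_n$, set $\rho_S=r\prod_j6a_{\omega_j}$. Applying \eqref{eq:step} $n$ times gives the implication. Finally, $\sum_S\rho_S\le r\,k^{2m+1}2^{-n}$.
\end{proof}

\begin{lemma}\label{lem:null}
There are $\theta,\epsilon>0$ such that $\Lambda_v$ is $(F,\theta)$-null whenever $\|v\|\le\epsilon$.
\end{lemma}

\begin{proof}
Let $c$ be a Lipschitz curve. Let $T$ be the set of $t$ for which $c(t)\in\Lambda_v$, $c'(t)$ exists, and $|c'(t)^{uu}|>|c'(t)|/4$. For each $t\in T$ there is $j\ge1$ such that
\[ |s-t|\le1/j\quad\Longrightarrow\quad c(s)-c(t)\in\mathcal C(c(t))\ \text{ and }\ |c(s)-c(t)|\ge|s-t|/j. \]
Thus $T$ is a countable union of sets $T'$, each of diameter at most $1/j$ for a value of $j$ that works throughout $T'$. By Lemma \ref{lem:pairs}, $T'\cap c^{-1}(S)$ has diameter at most $j\rho_S$ for every $S\in\mathcal S_n$. So each $T'$, and hence $T$, has measure zero.

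The same two arguments apply to $f_v^{-1}$ and $E^{ss}$. Consequently, for almost every $t\in c^{-1}(\Lambda_v)$, the vector $w=c'(t)$ has $|w^{uu}|,|w^{ss}|\le|w|/4$; for a zero bundle this is automatic. Hence $|w^c|\ge|w|/2$. Let $\kappa\ge1$ bound the norm of the projection onto $E^c$ along $F$. Then $|w^c|\le\kappa|w-Pw|$, so $\theta=1/(2\kappa)$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:franks}]
Take $\epsilon\le\frac12$ from Lemma \ref{lem:null}, small enough that $h_v$ is defined for $C^1$ maps with $\|v\|\le\epsilon$. Put
\[ \kappa_1=\max_\D|Df(x)^{-1}|,\qquad C=2C_0\kappa_1,\qquad\delta=\epsilon/(2C). \]
Replace $V$ by an open neighbourhood of $\Lambda$ whose closure lies in $V\cap\D$. Decrease $\eta$ so that $\eta\le\epsilon/2$, and so that $\Lambda_v\subset V$ whenever $\|v\|\le\epsilon$ and $\sup|v|\le\eta$. Define the error
\[ e(v)=\max_{x\in\Lambda}\big|\big(Df_v(h_vx)-A(x)\big)P(h_vx)\big|. \]

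Starting from $v_0=0$, we construct $v_j\in C_c^\infty(V,\R^d)$ with
\begin{equation}\label{eq:iter}
\sup|v_{j+1}-v_j|\le2^{-j-1}\eta,\quad\sup|Dv_{j+1}-Dv_j|\le C_0\kappa_1e(v_j),\quad e(v_{j+1})\le\tfrac12e(v_j).
\end{equation}
Since $e(0)\le\delta$, these bounds keep $\|v_j\|\le\epsilon/2$. If $e(v_j)=0$, take $v_{j+1}=v_j$. Otherwise define, for $y=h_{v_j}(x)$,
\[ B(y)=Df(y+v_j(y))^{-1}\big(A(x)-Df_{v_j}(y)\big)P(y), \]
and extend $B$ continuously to $\D$ with $|B|\le\kappa_1e(v_j)$. Apply Proposition \ref{prop:fix} with $\bar v=v_j$ and a small tolerance $\eta'$. Call the resulting map $v$, and set $v_{j+1}=v_j+v$. At the point $y'=h_{v_{j+1}}(x)$ we have
\[ Df_{v_{j+1}}(y')P(y')=Df(y'+v_{j+1}(y'))\big(I+Dv_j(y')+B(y')\big)P(y')+O(\eta'). \]
As $\eta'\to0$, the point $y'$ tends to $y$ uniformly in $x$. So the right side tends uniformly to
\[ Df_{v_j}(y)P(y)+Df(y+v_j(y))B(y)P(y)=A(x)P(y). \]
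Hence \eqref{eq:iter} holds for small $\eta'$.

The sequence $v_j$ converges in the $C^1$ topology. Its limit $v$ satisfies $\sup|v|\le\eta$, $\sup|Dv|\le Ce(0)$ and $e(v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(a)]
Thinness is open, so it suffices to treat $f$ itself. Take $E^{ss}=E^s$ and $E^{uu}=E^u$, so that $F=\R^d$. Theorem \ref{theo:franks} gives flexibility, and Lemma \ref{lem:null} gives pure unrectifiability.

To exclude blenders, put $s=\dim E^s$ and apply Lemma \ref{lem:pairs} with $v=0$. If $x,y\in S$ and $|y-x|>\rho_S$, then $y-x\notin\mathcal C(x)$. So its stable component, computed at any fixed point of the small set $S$, has norm at least $|y-x|/2$. It follows that $S$ is covered by $O(\rho_S^{-s})$ balls of radius $2\rho_S$. Since $\sum_S\rho_S\to0$, the set $X$ has zero $(s+1)$-dimensional Hausdorff measure. The same then holds for $W^s(\Lambda)=\bigcup_nf^{-n}(X)$.

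Let $\gamma$ be a disc of dimension $u\le d-s-1$. The difference set $(W^s(\Lambda)\cap U)-(\gamma\cap U)$ has zero $(s+1+u)$-dimensional measure, so it omits arbitrarily small vectors $\tau$. Let $\phi$ be a diffeomorphism close to the identity that equals translation by $\tau$ near $\D$. Then $g=\phi^{-1}f\phi$ is close to $f$, and $\gamma$ misses $W^s_{\rm loc}(\Lambda_g)$. The same argument applies to $f^{-1}$.
\end{proof}

\section{Rigidity of blenders}\label{sec:rigid}

Let $\Lambda$ be a covering blender. We will show that, although $\Lambda$ is totally disconnected, it satisfies an approximate fundamental theorem of calculus in the centre direction, uniformly under perturbation.

We measure lengths $|\cdot|$ of paths, and radii of discs, in a metric adapted to the dominated splitting \cite{Go2}. A \textit{centre arc} is a $C^1$ arc in a local unstable manifold that is tangent to a fixed narrow cone field around $E^c$. Such arcs are obtained by intersecting local unstable manifolds with planes parallel to $E^s\oplus E^c$. By domination and continuity, there are $r_0>0$ and $\lambda,\vartheta\in(0,1)$ such that the following holds for all $g$ near $f$ and all $p\in\Lambda_g$.
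\begin{enumerate}[(i)]
\item The disc $W^u_{r_0}(p)$ lies in a single $\D_i$. On it, $g^{-1}$ contracts lengths by at least the factor $\lambda$ and maps centre arcs to centre arcs.
\item If a centre arc $I$ and a path $\sigma$ in a strong unstable leaf both lie in $W^u_{r_0}(p)$, then for all $n\ge0$
\[ |g^{-n}\sigma|\le\vartheta^n\,\frac{|\sigma|}{|I|}\,|g^{-n}I|. \]
\end{enumerate}
Fix $R$ with $3R/(1-\lambda)<r_0$, and take $\rho$, $q$ and $\mathcal U$ from Definition \ref{def:cover}. We may assume $\rho\le R$. Write $\hat g=g^q$. A centre arc is \textit{admissible at $p$} if it has length at most $\rho$ and lies in $W^u_\rho(p)$, where $p\in\Lambda_g$ is within $\rho$ of $G$.

\begin{lemma}\label{lem:ftc}
After shrinking $\mathcal U$, there are $C$ and $n_0$ such that the following holds for all $g\in\mathcal U$ and $n\ge n_0$. Let $I$ be admissible at $p$, with $|I|\ge\rho/4$. Let $x,y$ be the endpoints of $\hat g^{-n}I$, and let $Z=\Lambda_g\cap\hat g^{-n}W^u_{r_0}(p)$. Then every $C^1$ map $\psi$ defined near $\D$ satisfies
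\[ |\psi(y)-\psi(x)|\le C\Big(\vartheta^n\sup_\D|D\psi|+\sup_Z|D\psi|\Big)|y-x|. \]
\end{lemma}

\begin{proof}
We repeatedly cut arcs and slide the pieces along strong unstable leaves towards $\Lambda_g$. Fix a small $\rho_1<\rho/4$. Call an admissible arc \textit{long} if its length exceeds $\rho_1$, and \textit{short} otherwise. A long arc is cut into at most $K=\lceil\rho/\rho_1\rceil$ pieces of length at most $\rho_1$. A short arc forms a single piece.

Consider a piece with endpoints $z_0,z_1$. By (C) there is $z_0'\in W^{uu}_R(z_0)$ with $\hat g(z_0')\in G$. Take a centre arc extending a length $\rho$ to either side of $\hat g(z_0')$. Its preimage under $\hat g$ has length bounded below on each side of $z_0'$, and is uniformly transverse to the strong unstable leaves. These leaves have codimension one in the unstable manifold, and vary continuously. So, if $\rho_1$ and $\mathcal U$ are small enough, the preimage meets $W^{uu}_{2R}(z_1)$ at a point $z_1'$.

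The subarc from $\hat g(z_0')$ to $\hat g(z_1')$ is admissible at $\hat g(z_0')$. We call it a \textit{child} of the arc that was cut. We call the leaf paths from $z_0$ to $z_0'$ and from $z_1$ to $z_1'$ \textit{jumps}; each has length at most $2R$. Repeat the construction on every child, starting with $I$ as generation $0$. Suppose that an arc $J$ of this family is admissible at $p_J$. By (i) and the choice of $R$, all its descendants and their jumps, pulled back to the time of $J$, lie in $W^u_{r_0}(p_J)$.

Let $\mathcal I_m$ consist of the arcs of generation $m$, pulled back by $\hat g^{-n-m}$. Pull back the jumps likewise, and let $S_m$ be the total length of those made from generations $0,\dots,m-1$. These jumps and the arcs in $\mathcal I_m$ form a path from $x$ to $y$. Therefore
\begin{equation}\label{eq:path}
|\psi(y)-\psi(x)|\le C\Big(S_m\sup_\D|D\psi|+\sum_{J\in\mathcal I_m}|J|\sup_J|D\psi|\Big).
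\end{equation}
Here and below, constants are independent of $g$, $I$, $m$ and $n$.

The path lies in the small disc $\hat g^{-n}W^u_{r_0}(p)$. Choose a unit linear functional $\ell$ with $|w|\le C|\ell(w)|$ on the centre cones there. It is monotone along centre arcs, and its increment $\Delta\ell(J)$ satisfies $|J|\le C|\Delta\ell(J)|$. Put $L_m=\sum_{J\in\mathcal I_m}|\Delta\ell(J)|$. Cutting leaves this sum unchanged, and sliding changes it by at most a constant times the lengths of the jumps. Hence
\[ L_m\le L_0+CS_m,\qquad L_0\le|y-x|. \]

To bound $S_m$, charge each jump to the most recent long arc in its line of descent. Such an arc exists because $I$ is long. A short arc has only one child. So the jumps charged to a long arc $J$, pulled back to the time of $J$, have total length at most $4KR/(1-\lambda)$. Since $|J|>\rho_1$, property (ii) gives
\[ S_m\le C\sum_{j<m}\vartheta^{n+j}L_j. \]
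For large $n$, induction on $m$ now gives $L_m\le2L_0$ and $S_m\le C\vartheta^nL_0$.

Finally, every arc in $\mathcal I_m$ with $m\ge1$ has an endpoint in $Z$, and the lengths of these arcs tend to zero uniformly. Let $m\to\infty$ in \eqref{eq:path} and use the uniform continuity of $D\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rigid}]
Suppose first that $\Lambda$ is purely unrectifiable. Take $g=f$ and $x,y$ as in Lemma \ref{lem:ftc}, with $4C\vartheta^n<1$. Let $\ell$ be a unit functional with $\ell(y-x)=|y-x|$. Lemma \ref{lem:lip}, with $\theta=1$, gives $\varphi$ such that $|\varphi|\le\eta$, $|D\varphi|\le3$, and $|D\varphi-\ell|<\eta$ on $\Lambda$. Applying Lemma \ref{lem:ftc} to $\psi=\ell-\varphi$ gives
\[ |y-x|-2\eta\le C(4\vartheta^n+\eta)|y-x|, \]
which is false for small $\eta$.

Suppose now that $\Lambda$ is flexible, and let $\delta$ correspond to $\mathcal U$. We will prescribe different derivatives on two nearby unstable manifolds. The subshift is transitive and infinite, so each of its $k$ symbols can be preceded by two different words of length $k$. Assign distinct real numbers to the words of length $k$, each of modulus less than $\min(1,\delta/\sup_\Lambda|Df|)$. Let $\delta'>0$ be the smallest gap between these numbers.

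Take $n$ large, and then $N\ge n$ much larger. For $z\in\Lambda$, let $\alpha(z)$ be the number assigned to the itinerary of $z$ on $[-N-k,-N-1]$. By flexibility, some $g\in\mathcal U$ satisfies
\[ Dg\circ h_g=(1+\alpha)Df\quad\text{on }\Lambda. \]
All the following estimates are uniform over $\mathcal U$, so the choices of $n$ and $N$ do not depend on $g$.

Pick $p\in G$. Choose $p_1,p_2\in\Lambda_g$ whose itineraries agree with that of $p$ on $[-qn-N,\infty)$ and differ from each other in the preceding $k$ places. Their local unstable manifolds are graphs over $E^u(p)$, at a uniform distance that tends to zero as $N\to\infty$. Over a common segment in $E^c(p)$ they contain arcs $I_1,I_2$ of length about $\rho/2$, admissible at $p_1,p_2$. Let $x_j$, $y_j$ and $Z_j$ be as in Lemma \ref{lem:ftc}. For fixed $n$, the distances $|y_j-x_j|$ are bounded below, and $|x_1-x_2|+|y_1-y_2|\to0$ as $N\to\infty$.

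Put $z=h_g^{-1}(\hat g^{-n}p)$ and $T=Df(z)$. By (i), the points of $Z_j$ have the itinerary of $\hat g^{-n}p_j$ on $(-\infty,qn]$. So $\alpha$ is a constant $\alpha_j$ on $h_g^{-1}Z_j$, with $|\alpha_1-\alpha_2|\ge\delta'$. Moreover, the points of $h_g^{-1}Z_j$ share the itinerary of $z$ on $[-n,n]$. Thus $Dg=(1+\alpha_j)T+o(1)$ on $Z_j$ as $n\to\infty$. Lemma \ref{lem:ftc}, applied to $\psi=g-(1+\alpha_j)T$, yields
\[ g(y_j)-g(x_j)=(1+\alpha_j)T(y_j-x_j)+o(1)|y_j-x_j|,\qquad j=1,2. \]
Subtract these two equations. Since the maps in $\mathcal U$ are uniformly Lipschitz, for $N$ large enough we obtain
\[ \delta'\,|T(y_1-x_1)|\le o(1)|y_1-x_1|. \]
This is impossible for large $n$, because $|T^{-1}|$ is bounded.
\end{proof}

\section{Construction of covering blenders}\label{sec:constr}

The construction in this section follows the probabilistic method of Moreira and Yoccoz \cite{MY}, which was applied to blenders in \cite{MS, ACW}. We give it in full because we need the specific property (C). We start with a statement about affine maps of the line.

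Let $0<\lambda<\frac13$ and $N\lambda>1$. For $t\in\R^N$ and $\omega\in\{1,\dots,N\}^n$, put $t_\omega=\sum_{i=1}^n\lambda^{i-1}t_{\omega_i}$. Let $m=\lfloor\sqrt n\rfloor$, and let $\omega|m$ be the prefix of $\omega$ of length $m$.

\begin{lemma}\label{lem:MY}
For a dense set of $t\in\R^N$ there is $H>0$ such that the following holds for every integer $b\ge1$ and infinitely many $n$. There are a non-empty set $E\subset[-H+3,H-3]$, and numbers $|\tau_\pi|\le H\lambda^n$ indexed by the words $\pi$ of length $m$, such that the maps
\[ B_\omega(\zeta)=\lambda^{n+2b}\zeta+t_\omega+\tau_{\omega|m} \]
satisfy: if $\operatorname{dist}(\zeta,E)\le2\lambda^n$, then $\operatorname{dist}(B_\omega^{-1}\zeta,E)\le\lambda^n/2$ for some $\omega$.
\end{lemma}

\begin{proof}
Set
\[ Q_n(t)=\lambda^{-n}N^{-2n}\,\#\{(\omega,\omega'):|t_\omega-t_{\omega'}|\le\lambda^n\}, \]
and choose $t$ uniformly in a given cube. Suppose that $\omega$ and $\omega'$ first differ in place $j+1$. Then the linear form $t_\omega-t_{\omega'}$ has a coefficient of modulus at least $\lambda^j/2$, so the pair is counted with probability $O(\lambda^{n-j})$. There are at most $N^{2n-j}$ such pairs. Including the equal pairs as $j=n$, the expectation of $Q_n$ is $O(\sum_j(N\lambda)^{-j})=O(1)$. By Fatou's lemma, the cube contains a $t$ for which $Q_n+Q_{n-m}$ is bounded along an infinite sequence of $n$. Fix this $t$ and this sequence. The constants $c_i>0$ below do not depend on $n$.

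Define
\[ \nu_\pi(\zeta)=(N\lambda)^{-n}\,\#\{\omega:\omega|m=\pi,\ |t_\omega-\zeta|\le\lambda^n/2\},\qquad\nu=\sum_\pi\nu_\pi. \]
These functions are supported in a fixed interval $[-H+3,H-3]$, and
\[ \int\nu=1,\qquad\int\nu^2\le Q_n,\qquad\int\sum_\pi\nu_\pi^2\le(N\lambda)^{-m}Q_{n-m}. \]
By the Cauchy--Schwarz and Markov inequalities, there is a set $E$ of measure at least $c_1$ on which $\nu\ge c_1$ and $\sum_\pi\nu_\pi^2\le c_1^{-1}(N\lambda)^{-m}$. At each point of $E$, at least $c_1^3(N\lambda)^m$ of the $\nu_\pi$ are then non-zero.

Choose the $\tau_\pi$ independently and uniformly in $[-H\lambda^n,H\lambda^n]$. Let $\zeta$ be within $2\lambda^n$ of $E$. There are at least $c_1^3(N\lambda)^m$ words $\omega$ with distinct prefixes and $|t_\omega-\zeta|\le3\lambda^n$. The corresponding points $B_\omega^{-1}\zeta$ are independent, and each is uniform on an interval of length $2H\lambda^{-2b}$ containing $E$. So all of them miss $E$ with probability at most $\exp(-c_2(N\lambda)^m)$.

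The $2\lambda^n$-neighbourhood of $E$ has a $\frac12\lambda^{2n+2b}$-dense subset with $O(\lambda^{-2n})$ points. Since $(N\lambda)^m/n\to\infty$, for large $n$ one choice of the $\tau_\pi$ works for all these points. The conclusion follows because $B_\omega^{-1}$ has slope $\lambda^{-n-2b}$.
\end{proof}

We also use the following result \cite[Theorem B$'$]{ACW}. Let $\mu$ be an ergodic hyperbolic measure of a $C^2$ diffeomorphism $f$, and let $\delta>0$. Then every $C^1$-neighbourhood of $f$ contains a map $g$ with a horseshoe that is $\delta$-close to $\operatorname{supp}\mu$ and has entropy greater than $h(\mu)-\delta$. In a suitable chart, $g$ is locally affine near this horseshoe, with a constant diagonal linear part. Its eigenvalues are positive and distinct, and their logarithms are $\delta$-close to the exponents of $\mu$.

\begin{proof}[Proof of Theorem \ref{theo:main}(b)]
The statement is unchanged on passing to inverses. So we may assume that $h(\mu)$ exceeds the smallest positive exponent of $\mu$. Then $\dim E^u\ge2$, by Ruelle's inequality.

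\textit{An affine model.} The quoted result gives $g$ close to $f$ and an affine horseshoe in $\Lambda_g$ with entropy greater than $\log\xi$, where $\xi$ is the weakest unstable eigenvalue. Let $z$ be the corresponding coordinate. We pass to a full shift by the usual marker argument, concatenating loops of a common large length $q$ in the subshift (compare \cite[Proposition 7.8]{ACW}). This gives a compact set $\Sigma$ with the following properties:
\begin{itemize}
\item the sets $\Sigma,g\Sigma,\dots,g^{q-1}\Sigma$ are disjoint; we call their union the tower;
\item $g^q|_\Sigma$ is conjugate to the full shift on $\{0,1,\dots,N\}$, with $N>\xi^q>3$;
\item $g^q$ is affine near each one-symbol cylinder.
\end{itemize}
Put $\lambda=\xi^{-q}$, and place the origin at the point of $\Sigma$ with constant symbol $0$. The inverse branches of $g^q$ act on $z$ by $z\mapsto\lambda z+t_j$, with $t_0=0$. Small translations in $z$ near the cylinders change $t_1,\dots,t_N$ independently. So we may assume that Lemma \ref{lem:MY} applies.

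Choose a small $r>0$ such that $g^{\pm1}$ is affine on the $r$-ball around each point of the tower. We also require the set $\{\omega_{-1}=0,\ \omega_0\ne0\}\subset\Sigma$ to be more than $3r$ away from the rest of the tower. Choose $b$ so large that $\lambda^bH<r/100$, and that points of $\Sigma$ with symbol $0$ throughout $[-b,b-1]$ are within $r/100$ of the origin.

\textit{The perturbation.} Take a large $n$ given by Lemma \ref{lem:MY}. The cylinders
\[ \Sigma_\pi=\{\omega_{-1}=0,\ \omega_0\cdots\omega_{m-1}=\pi\},\qquad\pi\in\{1,\dots,N\}^m, \]
are at mutual distance at least $5\sigma$, where $\sigma=e^{-C_1m}$ and $C_1$ is independent of $n$. Precompose $g$ with translation by $-\tau_\pi$ in $z$ on the $\sigma$-neighbourhood of $\Sigma_\pi$, cut off within its $2\sigma$-neighbourhood. The resulting map $\tilde g$ is at $C^1$-distance $O(\lambda^n/\sigma)$ from $g$, which tends to zero. The points of the tower move by $O(\lambda^n)$, which is much less than $\sigma$.

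Consider the orbits of $\tilde g$ coded by concatenations of blocks $0^b\omega0^b$, with $\omega\in\{1,\dots,N\}^n$. They form a horseshoe $\tilde\Lambda$, on which $D\tilde g$ is the original diagonal matrix. Let $\tilde\Sigma\subset\tilde\Lambda$ be the set of points at the start of a block, and let $Q=q(n+2b)$ be the return time.

Let $Y$ be the ball of radius $r/10$ about the origin in the strong unstable coordinates. A \textit{flat disc of height $\zeta$} is a constant graph over $Y$ with $z=\lambda^b\zeta$, whose stable coordinate is that of some point of $\tilde\Sigma$. That coordinate depends only on the past of the point, so any block may follow.

Follow an unstable disc of radius $r/2$ at a point of $\tilde\Sigma$ backwards through one block $0^b\omega0^b$. It remains in the affine balls and meets the support of the perturbation only once. At that moment it has diameter $O(\lambda^n)$, so it lies where the perturbation is a translation. Hence $\tilde g^{-Q}$ is affine near this disc, and it acts on heights by $B_\omega$. Its image is a tiny disc around a point of $\tilde\Sigma$. By Lemma \ref{lem:MY}, every flat disc with height within $2\lambda^n$ of $E$ therefore has a subdisc that $\tilde g^Q$ maps onto a flat disc with height within $\lambda^n/2$ of $E$.

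\textit{Robustness.} Let $\Gamma(\eta,\beta)$ be the family of graphs over $Y$ that are $\eta$-close in the $C^1$ topology to a flat disc with height within $\beta$ of $E$. The linear part of $\tilde g^Q$ strongly contracts the slopes of graphs and distances in the stable coordinate. So we may fix a small $\eta$, and then a neighbourhood $\mathcal W$ of $\tilde g$, such that for every $g'\in\mathcal W$:
\begin{quote}
each disc of $\Gamma(\eta,2\lambda^n)$ has a subdisc that follows a block and is mapped by $g'^Q$ onto a disc of $\Gamma(\eta/2,\lambda^n)$.
\end{quote}
Iterating gives nested subdiscs. So each disc of $\Gamma(\eta,2\lambda^n)$ contains a point whose forward orbit follows blocks forever, and in particular stays in $\D$. Thus $\Gamma(\eta,2\lambda^n)$ is a hyperbolic blender for $g'$ and $\Lambda_{g'}$.

It remains to check (C). For small $\mathcal W$, the strong unstable graphs over $Y$ in the local unstable manifolds of $\tilde\Sigma_{g'}$ are $C^1$-close to flat discs. Let $G$ be the set of points of $\tilde\Sigma_{g'}$ whose strong unstable graph belongs to $\Gamma(\eta/2,\lambda^n)$. Applied to any strong unstable graph in $\Gamma(\eta,2\lambda^n)$, the nested subdiscs give a point $y'\in\tilde\Lambda_{g'}$ on that graph with $g'^Q(y')\in G$. In particular $G$ is non-empty. If $\rho$ is small and $y$ is as in (C), then the strong unstable graph through $y$ belongs to $\Gamma(\eta,2\lambda^n)$. This proves (C) with $R$ of order $r$. Replacing $G$ by a high backward iterate and decreasing $\rho$ makes $R$ as small as we wish.

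So $\tilde\Lambda_{g'}\subset\Lambda_{g'}$ is a covering blender for every $g'\in\mathcal W$. Pure unrectifiability passes to subsets. Flexibility passes to sub-horseshoes, by Tietze's extension theorem. By Theorem \ref{theo:rigid}, applied in the original chart, $\Lambda_{g'}$ has neither property.
\end{proof}

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{coro:generic}]
The map $g\mapsto Dg\circ h_g$ is continuous. It is open because $\Lambda_g$ is flexible for every $g$ near $f$. Hence preimages of dense sets are dense, and preimages of residual sets are residual. Locally constant cocycles are dense, since $\Lambda$ is totally disconnected.

Bochi and Viana \cite{BV} proved the following for any homeomorphism of a compact metric space and any ergodic measure. For a residual set of continuous $\GL(d,\R)$-cocycles, the Oseledets splitting is either trivial or extends to a dominated splitting over the support. Apply this to $f|_\Lambda$ and its measure of maximal entropy. This measure has full support, and $h_g$ sends it to the corresponding measure of $\Lambda_g$. Hyperbolicity excludes the trivial case.
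\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:henon}]
Only a bounded region is involved, so we may regard $f_\xi$ as a diffeomorphism of $S^3$. The first two coordinates of \eqref{eq:H} have a full two-symbol horseshoe in $[-1,1]^2$; see \cite{HMT}. As a smooth surface horseshoe, it is thin. The horseshoe of $f_\xi$ is the graph over it of $z=-\sum_{n\ge0}\xi^{-n-1}x_n$, where $x_n$ is the first coordinate of the $n$-th iterate. The exponents of an ergodic measure are its two planar exponents and $\log\xi$, and the maximal entropy is $\log2$. This proves the first statement.

On the planar horseshoe $4x^2\ge1.075$, so $|8x|>4.1$. The cone $|w_y|\le|w_x|$ is therefore invariant, and $|w_x|$ grows in it by a factor of at least $3.8$. For $1<\xi<2$ this gives a dominated splitting $E^s\oplus E^c\oplus E^{uu}$ with $E^c$ vertical. The outer bundles carry the planar exponents, so they are thin.
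\end{proof}

\section{Discussion}\label{sec:disc}

Thinness has a finite certificate. Take $E^{uu}=E^u$. For every ergodic $\mu$ and every $n$, the entropy minus the smallest positive exponent is at most $\frac1n\log\sum_{|\omega|=n}a_\omega$. Together with Lemma \ref{lem:sum}, this shows that $\Lambda$ is thin if and only if this sum, and its analogue for $f^{-1}$, are less than one for some $n$. Such inequalities are suited to interval arithmetic. They complement the algorithm of \cite{HMT}: a family of u-tubes certifies a blender, while these sums certify that there is none nearby and that Franks' lemma holds.

Several questions are not settled here. Theorem \ref{theo:main} says nothing when $\max_\mu(h(\mu)-\chi(\mu))=0$. Part (b) concerns perturbations of $f$, so Corollary \ref{coro:henon} does not assert that $f_\xi$ itself has a blender for every $\xi<2$. Theorem \ref{theo:rigid} obstructs the realisation of cocycles; we have not shown that it obstructs the realisation of their periodic data. The fixed point argument needs a convex set of perturbations, so it does not directly give a conservative version.

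Finally, Proposition \ref{prop:fix} holds for maximal invariant sets that are not hyperbolic. Its hypothesis fails in neutral directions, where a Lipschitz perturbation can create an arc of periodic points. A substitute for it there might help to decide whether blenders account for all $C^1$-robust nonhyperbolicity, which we do not address.

\end{document}
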